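\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sz}{\mathsf n}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\II}{\mathrm{I\!I}}
\DeclareMathOperator{\re}{Re}
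\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}

\title{Stable non-holomorphic minimal spheres in quintic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct embedded stable minimal 2-spheres that are neither holomorphic nor antiholomorphic in an open set of quintic threefolds, endowed with their Ricci-flat K\"ahler metrics. The spheres are obtained by joining two lines, taken with opposite orientations, through a small neck. The neck is stabilised by negative bisectional curvature, which we locate near a conifold degeneration. Every area minimising 2-cycle in a quintic is (anti)holomorphic, whereas our spheres minimise area only locally and are null-homotopic. Thus stability does not characterise the rational curves of a Calabi--Yau threefold, even when its second Betti number is one.
\end{abstract}

\maketitle

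\section{Introduction}

By Wirtinger's inequality, a compact complex curve in a K\"ahler manifold, with either orientation, has least area in its homology class. In particular it is a stable minimal surface. Whether stability alone forces a minimal surface to be (anti)holomorphic is an old question. Lawson--Simons \cite{LS} answered it positively in complex projective space. Siu--Yau \cite{SY} did so for 2-spheres in K\"ahler manifolds of positive bisectional curvature, and this is how they found the rational curves in their proof of the Frankel conjecture. By Micallef \cite{Mi} the answer is also positive in flat 4-tori, if one allows every complex structure compatible with the metric. Yau \cite[Problem 64]{Y2} raised the problem of classifying the stable minimal 2-spheres of a simply connected Ricci-flat K\"ahler manifold. Every compact manifold of this kind contains such spheres, possibly branched, by Sacks--Uhlenbeck \cite{SU}. The simplest conceivable answer is that they are just the rational curves.

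In complex dimension 2 this answer is wrong. Micallef--Wolfson proved that the non-holomorphic minimal sphere in the double cover of the Atiyah--Hitchin manifold is strictly stable \cite{MW1}. They later found a hyperk\"ahler K3 surface with a homology class whose area minimisers are not sums of holomorphic curves \cite{MW2}. Foscolo \cite{Fo} transplanted the Atiyah--Hitchin sphere into collapsing K3 surfaces. For related examples in K\"ahler--Einstein manifolds of non-zero scalar curvature see Arezzo \cite{Ar} and Arezzo--La Nave \cite{AL}.

The examples on K3 surfaces make use of a large second homology group. A smooth quintic threefold $X\subset\PP^4$ is at the opposite extreme. It carries a Ricci-flat K\"ahler metric, unique up to scale \cite{Y1}. The holonomy is $SU(3)$, so the only parallel complex structures are $\pm J$. Moreover $\pi_2(X)=H_2(X;\Z)\simeq\Z$ is generated by a line. Hence every area minimiser in a homology or homotopy class is (anti)holomorphic, and global minimisation cannot produce a counterexample. To our knowledge it has remained open whether a quintic contains any stable minimal surface other than its complex curves. Our main result, Theorem \ref{thm:main}, gives the following.

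\begin{theorem*}
There is a non-empty open set of smooth quintic threefolds whose Ricci-flat K\"ahler metric contains an embedded stable minimal $2$-sphere that is null-homotopic, and therefore neither holomorphic nor antiholomorphic.
\end{theorem*}

\begin{remark*}
Nothing of the kind happens in complex dimension 2. By Webster's formula \cite{We} an embedded minimal sphere in a hyperk\"ahler 4-manifold has self-intersection at most $-2$, so it is never null-homologous.
\end{remark*}

\begin{remark*}
The set in the theorem is open in the Euclidean topology, and we make no claim about the other quintics. Stable means that the second variation of area is non-negative. We prove the stronger statement that no small variation decreases the area, but we do not rule out Jacobi fields.
\end{remark*}

The spheres come from a gluing construction. Let $\Sigma_1,\Sigma_2$ be rigid rational curves meeting at one point $p$, and reverse the orientation of $\Sigma_2$. In coordinates where the two curves are the first two axes, we replace the node by the neck $z_1\bar z_2=t$. For orthogonal axes in flat space this neck is a minimal surface, the Lagrangian catenoid, and opening it costs no area. If the axes are not orthogonal, opening a neck saves area. This is the two-dimensional case of the angle criterion of Morgan \cite{Mo} and Lawlor \cite{La}. In a curved manifold there is a further term: for nearly orthogonal curves and unit speed coordinates, the least energy of a sphere with neck parameter $t$ is approximately
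\begin{equation}\label{eq:heuristic}
\Area(\Sigma_1)+\Area(\Sigma_2)-4\pi\re(\delta t)-4\pi\kappa\,|t|^2\log\frac1{|t|}.
\end{equation}
Here $\delta$ is the Hermitian product of the two tangent vectors at $p$, and $\kappa$ is their bisectional curvature plus a contribution from the second fundamental forms, see \eqref{eq:kappa}. If $\kappa<0$ and $\delta$ is small but non-zero, then \eqref{eq:heuristic} has a local minimum at some $t\neq0$. Theorem \ref{thm:gluing} turns this minimum into a stable minimal sphere, in any compact K\"ahler manifold.

The proof of Theorem \ref{thm:gluing} occupies Sections \ref{sec:approx} and \ref{sec:perturb}. It is a Lyapunov--Schmidt reduction for the Dirichlet energy. Besides $t$, the reduction keeps track of the two points at which the neck is attached, since these can be moved at very little cost. The interaction between holomorphic and antiholomorphic bubbles was studied by Topping \cite{Top} for maps to $S^2$, and constraints on the tangent planes at the two ends of a harmonic neck were found by Yin \cite{Yin}.

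To apply the gluing theorem we need information about a metric which is not explicit. This is the subject of Section \ref{sec:ambient}. We start from a nodal quintic containing two planes, so that there are many lines to choose from. Near a node the metric is known by the work of Hein--Sun \cite{HS}, and there we find two orthogonal lines with $\kappa<0$. We then smooth the quintic so that these lines survive and become rigid. How small $\delta$ must be depends on the smoothing, so approximate orthogonality is not enough. A winding number argument makes the lines exactly orthogonal on a smooth quintic, and we perturb from there. Section \ref{sec:other} records a consequence for other K\"ahler manifolds.

\section{The ambient quintics}\label{sec:ambient}

In this section we find the quintics and the pairs of lines to which the gluing construction will be applied. The outcome is Proposition \ref{prop:family}.

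\subsection{Pairs of curves and the conifold}
We write a K\"ahler form locally as $\omega=\frac i2\partial\bar\partial\varphi$. The Hermitian product is then $\langle v,v'\rangle=g_{i\bar j}v^i\overline{v'^j}$ with $g_{i\bar j}=\varphi_{i\bar j}$, and the curvature is
\[
R_{i\bar jk\bar l}=-\varphi_{i\bar jk\bar l}+g^{m\bar n}\varphi_{ik\bar n}\,\varphi_{m\bar j\bar l}.
\]
Let $\Sigma_1,\Sigma_2$ be smooth complex curves through a point $p$, with unit tangent vectors $e_1,e_2$ and second fundamental forms $\II_1,\II_2$ at $p$. We call the curves \emph{orthogonal} if $\langle e_1,e_2\rangle=0$, and we set
\begin{equation}\label{eq:kappa}
\kappa=R(e_1,\bar e_1,e_2,\bar e_2)+|\langle\II_1(e_1,e_1),e_2\rangle|^2+|\langle\II_2(e_2,e_2),e_1\rangle|^2 .
\end{equation}
The sign of $\kappa$ is unchanged if the metric is rescaled. A compact curve is \emph{rigid} if its normal bundle has no non-zero holomorphic section.

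Our source of negative curvature is the conifold $\cK=\{W\in M_2(\C):\det W=0\}$ with its Ricci-flat cone metric $g_\cK$, which has potential $\varphi=(\tr WW^*)^{2/3}$ \cite{CdO}. Introduce coordinates by
\begin{equation}\label{eq:conifold}
W=\begin{pmatrix}1+z_3&z_1\\ z_2&z_1z_2/(1+z_3)\end{pmatrix}.
\end{equation}
The sets $\{z_2=0\}$ and $\{z_1=0\}$ are open subsets of two linear planes in $\cK$ meeting along a line. Any plane in $\cK$ consists of the matrices with a given image or with a given kernel. Hence any two planes in $\cK$ meeting along a line can be moved to this position by left and right unitary multiplication and transposition, which preserve $g_\cK$.

\begin{lemma}\label{lem:cone}
At $z=0$ the vectors $\partial_1,\partial_2,\partial_3$ are mutually orthogonal, and the $z_1$-axis and $z_2$-axis have $\kappa=-1$.
\end{lemma}

\begin{proof}
The potential is invariant under independent rotations of $z_1$ and $z_2$. Hence at the origin $g_{i\bar j}$ is diagonal and $\varphi_{11\bar k}=\varphi_{12\bar k}=\varphi_{22\bar k}=0$ for all $k$. In particular both second fundamental forms vanish. On $\{z_3=0\}$ we have $\varphi=(1+|z_1|^2)^{2/3}(1+|z_2|^2)^{2/3}$, so $g_{1\bar1}=g_{2\bar2}=\frac23$ and $R_{1\bar12\bar2}=-\frac49$.
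\end{proof}

\subsection{A nodal quintic}
In $\PP^4$ with homogeneous coordinates $x_0,\dots,x_4$ consider
\[
\Pi_1=\{x_2=x_4=0\},\qquad \Pi_2=\{x_1=x_4=0\},\qquad \ell=\Pi_1\cap\Pi_2,\qquad q=[1:0:0:0:0]\in\ell .
\]
Let $\sigma$ be the involution that changes the signs of $x_1$ and $x_2$. Let $P$ be a general $\sigma$-invariant quartic vanishing at $q$, and put
\[
F=x_4P+x_1x_2Q,\qquad Q=x_0^3+x_3^3+x_0x_1^2+x_3x_2^2 .
\]
The quintic $Y=\{F=0\}$ is $\sigma$-invariant and contains $\Pi_1\cup\Pi_2$.

\begin{lemma}\label{lem:nodal}
All the singularities of $Y$ are nodes. The point $q$ is a node, and it is the only one on the line $\{x_1=x_3=x_4=0\}$.
\end{lemma}

\begin{proof}
The admissible quartics include $x_1^4,\dots,x_4^4$ and $x_0^3x_3$. By Bertini's theorem $Y$ is smooth away from the hyperplane $\{x_4=0\}$. Inside this hyperplane, a direct check shows that $\{x_1x_2Q=0\}$ is a simple normal crossing divisor. The singular points of $Y$ are the zeros of $P$ on the three double curves of this divisor. The only base point of the admissible quartics is $q$, which lies on the double curve $\ell$ and is not a triple point. Thus a general $P$ has simple zeros on the double curves and does not vanish at the triple points. Near each such zero $F=x_4P+y_1y_2$, where $(x_4,P,y_1,y_2)$ are local coordinates, so the singularity is a node.

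On the line in the statement $Q=x_0^3$. Apart from $q$, the line therefore meets the double curves only at $[0:0:1:0:0]$, where a general $P$ is non-zero.
\end{proof}

\subsection{The Ricci-flat metrics}
All metrics on quintics are taken in the class of the Fubini--Study form $\FS$. Let $\{G=0\}$ be a quintic with at most nodes. By \cite{Y1,EGZ} it carries a unique closed positive current $\omega=\FS+i\partial\bar\partial\psi$, with $\psi$ bounded, such that
\begin{equation}\label{eq:MA}
\omega^3=c_G\,|\nabla G|^{-2}\,\FS^3 .
\end{equation}
Here $|\nabla G|$ is evaluated on the unit sphere of $\C^5$, and the constant $c_G$ is fixed by the total volume. On the smooth locus $\omega$ is a smooth Ricci-flat K\"ahler metric. By uniqueness, projective equivalences are isometries. We need two facts about these metrics. The first is a special case of \cite[Theorem 1.4]{HS}.

\begin{theorem}[Hein--Sun]\label{thm:HS}
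Let $g$ be the Ricci-flat metric of a nodal quintic. For each node there are $\mu>0$ and a biholomorphism $\Phi$ from a neighbourhood of the vertex of $\cK$ onto a neighbourhood of the node such that
\[
|\nabla^j(\Phi^*g-g_\cK)|=O(r^{\mu-j})\qquad\text{for all }j\geq0.
\]
Here $r$ is the distance from the vertex, and distances, norms and derivatives are those of $g_\cK$.
\end{theorem}

The second is the convergence theorem of Ruan--Zhang and Rong--Zhang \cite{RuZ,RoZ}. It is usually stated for one-parameter families. We need it for sequences, so we recall the argument of \cite{RoZ} in this form.

\begin{proposition}\label{prop:conv}
Let $G_k\to G_\infty$ be quintic polynomials such that $\{G_k=0\}$ is smooth and $\{G_\infty=0\}$ has at most nodes. Then the Ricci-flat metrics $\omega_k$ converge to $\omega_\infty$ smoothly on compact subsets of the smooth locus of $\{G_\infty=0\}$.
\end{proposition}

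\begin{proof}
Near a node the affine equation of $\{G_k=0\}$ has a non-degenerate critical point $q_k$, so $|\nabla G_k|\geq c\,|x-q_k|$. The Fubini--Study volume of a quintic inside a ball of radius $\rho$ is at most $C\rho^6$. Hence the functions $|\nabla G_k|^{-2}$ are uniformly integrable and $c_{G_k}\to c_{G_\infty}>0$. By \eqref{eq:MA} we get $\FS^3\leq C\omega_k^3$.

On a fixed coordinate ball away from the nodes, $\omega_k^3$ is therefore bounded below, while $\int\omega_k\wedge\FS^2$ is bounded above. The total volume is constant. These are the only inputs in the diameter estimate of \cite[Theorem 3.1]{Tos} and \cite[Theorem 2.1]{RoZ}, so the $\omega_k$ have bounded diameter. Being Ricci-flat, they satisfy uniform Sobolev and Poincar\'e inequalities.

Now regard $\FS=\omega_k-i\partial\bar\partial\psi_k$ as the solution of a Monge--Amp\`ere equation with background $\omega_k$ and bounded right-hand side. Yau's Moser iteration bounds the oscillation of $\psi_k$. The Chern--Lu inequality and the maximum principle, applied to $\log\tr_{\omega_k}\FS-C\psi_k$, then give $\FS\leq C\omega_k$. By \eqref{eq:MA} the two metrics are uniformly equivalent away from the nodes, and interior estimates bound all derivatives there. Every subsequential limit solves \eqref{eq:MA} with a bounded potential, and so equals $\omega_\infty$.
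\end{proof}

We can now choose our two lines in the nodal quintic $Y$.

\begin{lemma}\label{lem:lines}
There are lines $L_1\subset\Pi_1$ and $L_2\subset\Pi_2$, different from $\ell$ and contained in the smooth locus of $Y$, which meet at a point $p\in\ell\cap\{x_0\neq0\}$ and have the following properties. They are orthogonal, they have $\kappa<0$, and $L_1$ is not orthogonal to $\ell$.
\end{lemma}

\begin{proof}
Work in the affine chart $x_0=1$, in which $q$ is the origin, and let $g$ be the metric of $Y$. The map $\Phi$ of Theorem \ref{thm:HS} extends to a local biholomorphism of $\C^4$. Its differential $\Lambda$ at the origin maps $\cK$ onto the tangent cone of $Y$ at $q$. Since $\lambda^{-1}\Phi(\lambda\,\cdot)\to\Lambda$ as $\lambda\to0$, the dilated varieties $\lambda^{-1}Y$ with the metrics $\lambda^{-4/3}g$ converge smoothly away from the origin to $(\Lambda\cK,\Lambda_*g_\cK)$.

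The planes $\Pi_1,\Pi_2$ are invariant under dilations. We may assume that $\Lambda$ identifies them with the planes $\{z_2=0\}$ and $\{z_1=0\}$ of \eqref{eq:conifold}. Let $p_0\in\ell$ and $v_1,v_2,v_3$ be the images of the point $z=0$ and of the coordinate vectors there. Thus $v_3$ spans $\ell$, and $v_j,v_3$ span $\Pi_j$. The involution $\sigma$ preserves $g$, hence also $\Lambda_*g_\cK$, and it acts on $\Pi_2$ as a reflection fixing $\ell$. As $v_2$ is orthogonal to $v_3$, it is a multiple of $\partial_{x_2}$. By Lemma \ref{lem:nodal} the line through $q$ in the direction $v_2$ contains no other node.

Let $v_1'=v_1+\beta v_3$. By Lemma \ref{lem:cone} we can fix a small $\beta\neq0$ such that the lines through $p_0$ with directions $v_1',v_2$ have $\kappa<0$ in the cone. We can also require that the line through $q$ in the direction $v_1'$ contains no other node. At $p_0$ we have $\langle v_1',v_2\rangle=0$ and $\langle v_1',v_3\rangle\neq0$.

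For small $\lambda$ put $p=\lambda p_0$. By the smooth convergence above, there is a vector $v_2'=v_2+o(1)v_3$ which is $g$-orthogonal to $v_1'$ at $p$. Let $L_j$ be the line through $p$ in the direction $v_j'$. For small $\lambda$ these lines have $\kappa<0$, and $L_1$ is not orthogonal to $\ell$. They miss $q$ because they meet $\ell$ only at $p$. They miss the other nodes because their limits as $\lambda\to0$ do.
\end{proof}

\subsection{Smoothing}
We now deform $Y$ so as to keep $L_1,L_2$ and lose the planes. The rigidity argument is a variant of a standard one, cf.\ \cite{Ka}.

Let $L$ be a line in the smooth locus of a quintic, and let $S=\bigoplus S_d$ be the homogeneous coordinate ring of $L$. The derivatives of the defining polynomial in three directions normal to $L$ are quartics $h_1,h_2,h_3\in S_4$. The normal bundle of $L$ is the kernel of $(h_1,h_2,h_3)\colon\mathcal O(1)^{3}\to\mathcal O(5)$. So $L$ is rigid if and only if the determinant $D(h_1,h_2,h_3)$ of the induced map $S_1^{3}\to S_5$ is non-zero.

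\begin{lemma}\label{lem:det}
If $h_2,h_3\in S_4$ have no common zero, then $D(h_1,h_2,h_3)\neq0$ for general $h_1$.
\end{lemma}

\begin{proof}
The ring $\bar S=S/(h_2,h_3)$ is Gorenstein with socle in degree $6$. Hence multiplication identifies $\bar S_5$ with $S_1^*$ and $\bar S_4$ with $S_2^*$. The determinant is non-zero exactly when $h_1\colon S_1\to\bar S_5$ is an isomorphism, that is, when the bilinear form $(l,l')\mapsto h_1ll'\in\bar S_6$ on $S_1$ is non-degenerate. Since $\bar S_4=S_2^*$, every symmetric bilinear form on $S_1$ arises from some $h_1$.
\end{proof}

\begin{proposition}\label{prop:family}
There are a holomorphic family of smooth quintics $X_s\supset L_1\cup L_2$, parametrised by an open disc, and a point $s_*$ of the disc such that:
\begin{enumerate}
\item in $X_{s_*}$ the lines $L_1,L_2$ are rigid and orthogonal, and have $\kappa<0$;
\item there are values of $s$ arbitrarily close to $s_*$ for which $L_1,L_2$ are not orthogonal in $X_s$.
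\end{enumerate}
\end{proposition}

\begin{proof}
Let $M_s$ be the linear map that replaces $x_3$ by $x_3+sx_2$. It fixes $\Pi_1$ pointwise and preserves $\Pi_2$. Let $G$ be a general quintic polynomial vanishing on $L_1\cup L_2$, and set
\[
X_{\epsilon,s}=\{F\circ M_s+\epsilon G=0\}.
\]
The polynomial $G$ does not vanish at the nodes of $Y$. Near each node, the critical value of the affine equation of $X_{\epsilon,s}$ is thus $\epsilon$ times a non-vanishing function of $(\epsilon,s)$. So $X_{\epsilon,s}$ is smooth for all small $(\epsilon,s)$ with $\epsilon\neq0$.

Along $L_j$ choose the first normal direction inside $\Pi_j$. The normal derivatives of $F\circ M_s$ are then of the form $(0,h_2^s,h_3^s)$, where $h_2^0,h_3^0$ have no common zero. If $(k_1,k_2,k_3)$ are the normal derivatives of $G$, the determinant of $L_j$ in $X_{\epsilon,s}$ is
\[
\epsilon^2\big(D(k_1,h_2^s,h_3^s)+O(\epsilon)\big).
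\]
Any $k_1\in S_4$ occurs: take for $G$ a quartic times a linear form that vanishes on $L_1\cup L_2$ but not on $\Pi_j$. By Lemma \ref{lem:det}, for general $G$ both lines are rigid for all small $(\epsilon,s)$ with $\epsilon\neq0$.

Let $\delta(\epsilon,s)$ be the Hermitian product at $p$, in $X_{\epsilon,s}$, of the fixed tangent vectors $v_1',v_2'$ of the two lines. Define $\kappa(\epsilon,s)$ by \eqref{eq:kappa}. Since $M_s$ is an isometry from $X_{0,s}$ to $Y$, Proposition \ref{prop:conv} shows that both functions are continuous near $(0,0)$, and
\[
\delta(0,s)=\big\langle v_1',\,v_2'+s\,dx_2(v_2')\,\partial_{x_3}\big\rangle_Y .
\]
By Lemma \ref{lem:lines} this is a non-zero multiple of $\bar s$, and $\kappa(0,0)<0$.

Fix a small $s_0>0$, and then a much smaller $\epsilon\neq0$, and put $X_s=X_{\epsilon,s}$. For $|s|\leq s_0$ the quintic $X_s$ is smooth, the lines are rigid and $\kappa<0$. On $|s|=s_0$ the function $\delta(\epsilon,\cdot)$ has no zero and has winding number $-1$. Its zero set is therefore a non-empty compact subset of $\{|s|<s_0\}$. Take for $s_*$ a boundary point of this set.
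\end{proof}

\section{Approximate minimal spheres}\label{sec:approx}

In this section we write down a family of approximately harmonic spheres and compute their energy. Quintics play no role until Theorem \ref{thm:main}.

\subsection{Adapted charts}\label{sec:charts}
Let $(X,g,\omega)$ be a compact K\"ahler manifold. Let $\Sigma_1,\Sigma_2\subset X$ be smooth rational curves that meet only at $p$, with distinct tangent lines there. We identify $\PP^1$ with $\C\cup\{\infty\}$. An \emph{adapted chart} is a system of holomorphic coordinates $z$ centred at $p$ and ranging over the polydisc of radius $4$, together with biholomorphisms $f_j\colon\PP^1\to\Sigma_j$, such that
\begin{equation}\label{eq:adapted}
f_1(\zeta)=(\zeta,0,0,\dots),\quad f_2(\zeta)=(0,\zeta,0,\dots)\quad\text{for }|\zeta|<4,\qquad \varphi_{12\bar k}(0)=0\quad\text{for all }k.
\end{equation}
To obtain one, choose parametrisations with $f_j(0)=p$ and complete their tangent vectors to a basis by $v_3,v_4,\dots$. In any chart centred at $p$, consider the map
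\[
z\mapsto f_1(z_1)+f_2(z_2)+\sum_{k\geq3}z_kv_k+z_1z_2v_0 .
\]
Choose $v_0$ so that $\nabla_{\partial_1}\partial_2=0$ at $p$, and rescale $z$.

A \emph{configuration} consists of $(X,g,\Sigma_1,\Sigma_2)$ and an adapted chart. We attach to it the numbers
\[
E_0=\Area(\Sigma_1)+\Area(\Sigma_2),\quad \delta=\varphi_{1\bar2}(0),\quad A=\varphi_{1\bar12\bar2}(0),\quad B_1=\varphi_{11\bar2}(0),\quad B_2=\varphi_{22\bar1}(0).
\]
If $\delta=0$, then \eqref{eq:kappa} and \eqref{eq:adapted} give, at $p$,
\begin{equation}\label{eq:kappa:chart}
g_{1\bar1}\,g_{2\bar2}\,\kappa=-A+\frac{|B_1|^2}{g_{1\bar1}}+\frac{|B_2|^2}{g_{2\bar2}} .
\end{equation}

From now on we fix a family of configurations on a single smooth manifold, depending continuously in the $C^\infty$ topology on a parameter $s$. We make the following assumption:
\begin{equation}\label{eq:H}
\text{for $s=s_*$ the curves $\Sigma_1,\Sigma_2$ are rigid and orthogonal, and $\kappa<0$.}
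\end{equation}
We usually drop $s$ from the notation. Constants $c,C>0$, and those implicit in $O(\cdot)$, are uniform for $s$ near $s_*$ and do not depend on the small parameters $t,a$ introduced next.

\subsection{Construction of the initial maps}
Let $t\in\C\setminus\{0\}$ and $a=(a_1,a_2)\in\C^2$ be small. On $\PP^1$, with coordinate $\zeta$, set
\[
\xi=\frac t\zeta,\qquad T=\log\frac1{|t|},\qquad \theta=-\frac{\log|\zeta|}{T},\qquad \varrho=\min\{1,\max\{|\zeta|,|\xi|\}\}.
\]
The \emph{neck} is the annulus $\cA=\{|\zeta|\leq1,\ |\xi|\leq1\}$, along which $\theta$ runs from $0$ to $1$. The \emph{caps} are the discs $\{|\zeta|\geq1\}$ and $\{|\xi|\geq1\}$. We give $\PP^1$ a conformal metric that equals $|d\zeta|^2/|\zeta|^2$ on $\{|\zeta|\leq2,\ |\xi|\leq2\}$ and that, on each cap, is independent of $t$ when written in the corresponding coordinate. Thus $\cA$ is a flat cylinder of length $T$.

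Define $u=u_{t,a}\colon\PP^1\to X$ by
\begin{equation}\label{eq:initial}
u=\begin{cases}
f_1(\zeta+a_1)&\text{if }|\zeta|\geq2,\\
\big(\zeta+(1-\theta)a_1,\ \bar\xi+\theta a_2,\ 0,\dots,0\big)&\text{on }\cA,\\
f_2(\bar\xi+a_2)&\text{if }|\xi|\geq2.
\end{cases}
\end{equation}
On the annuli $1\leq|\zeta|\leq2$ and $1\leq|\xi|\leq2$ the adjacent formulas differ by $O(|t|+|a|/T)$, together with all derivatives. There we interpolate between them in the chart, using a fixed cut-off function. The map $u$ represents the class $[\Sigma_1]-[\Sigma_2]$ and satisfies
\begin{equation}\label{eq:du}
|du|+|\nabla du|+|\nabla^2du|\leq C\Big(\varrho+\frac{|a|}T\Big).
\end{equation}
We measure the size of the parameters by
\[
\sz=|t|^2T+\frac{|a|^2}{T},\qquad \eta=|a|+\frac1T .
\]

\subsection{Energy and tension estimates}
The energy of a map from $\PP^1$ to $X$ is
\[
E(u)=\frac12\int|du|^2=\int\big(|\partial_\zeta u|^2+|\partial_{\bar\zeta}u|^2\big)\,dA .
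\]
Here $dA$ is the Euclidean area element in $\zeta$, and $\partial_\zeta u$, $\partial_{\bar\zeta}u$ are the derivatives of the complex coordinates of $u$. With the same notation, $u^*\omega=(|\partial_\zeta u|^2-|\partial_{\bar\zeta}u|^2)\,dA$.

\begin{proposition}\label{prop:energy}
Let $b=a_1\partial_1-a_2\partial_2$. Then
\[
E(u_{t,a})=E_0-4\pi\re(\delta t)+\mathfrak q(t,a)+O(\eta\,\sz),
\]
where
\[
\mathfrak q(t,a)=4\pi A|t|^2T-4\pi\re\big(tB_1a_1+\bar tB_2a_2\big)+\frac{\pi}{T}|b|_p^2 .
\]
Moreover $c\,\sz\leq\mathfrak q\leq C\,\sz$ for $s$ near $s_*$.
\end{proposition}

\begin{proof}
Write $\approx$ for equality up to $O(\eta\,\sz)$. Since $|t||a|\leq\sz$, each of the quantities
\[
|t|^2,\qquad |t||a|/T,\qquad |a|^2/T^2,\qquad |a||t|^2T,\qquad |t||a|^2,\qquad |a|^3/T
\]
is $\approx0$. On a circle $|\zeta|=\rho$ in the neck we have
\begin{equation}\label{eq:circle}
u=o_\rho+\zeta\Big(\partial_1+\frac{\bar t}{\rho^2}\partial_2\Big),\qquad o_\rho=\big((1-\theta)a_1,\theta a_2,0,\dots,0\big).
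\end{equation}
In particular the image of the middle circle $\rho=|t|^{1/2}$ bounds an affine holomorphic disc $D$ centred at $o=\frac12(a_1,a_2,0,\dots,0)$. This circle cuts $\PP^1$ into $S_1=\{|\zeta|^2\geq|t|\}$ and $S_2=\{|\zeta|^2\leq|t|\}$. The cycles $u(S_1)+D$ and $u(S_2)-D$ are homologous to $\Sigma_1$ and $-\Sigma_2$. Therefore
\begin{equation}\label{eq:split}
E(u)=E_0-2\int_D\omega+2\int_{S_1}|\partial_{\bar\zeta}u|^2\,dA+2\int_{S_2}|\partial_\zeta u|^2\,dA .
\end{equation}

\emph{The disc.} Expand the metric about $o$. The linear terms integrate to zero, so
\[
\int_D\omega=\pi|t|\big(g_{1\bar1}(o)+g_{2\bar2}(o)\big)+2\pi\re\big(t\,g_{1\bar2}(o)\big)+O(|t|^2).
\]
By \eqref{eq:adapted} we have $g_{1\bar2}(o)=\delta+\frac12(B_1a_1+\overline{B_2a_2})+O(|a|^2)$. Hence
\begin{equation}\label{eq:disc}
\int_D\omega\approx\pi|t|\big(g_{1\bar1}(o)+g_{2\bar2}(o)\big)+\pi\re\big(2\delta t+tB_1a_1+\bar tB_2a_2\big).
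\end{equation}

\emph{The two halves.} The cap $|\zeta|\geq1$ contributes $O(|t|^2+|a|^2/T^2)\approx0$ to the integral over $S_1$. For $|t|^{1/2}\leq\rho=|\zeta|\leq1$ we have
\[
\partial_{\bar\zeta}u=-\frac{\bar t}{\bar\zeta^2}\partial_2+\frac{b}{2T\bar\zeta},\qquad
|\partial_{\bar\zeta}u|^2=\frac{|t|^2}{\rho^4}g_{2\bar2}(u)+\frac{|b|_u^2}{4T^2\rho^2}-\re\frac{t\,\langle b,\partial_2\rangle_u}{T\rho^2\zeta}.
\]
Expand the metric about $o_\rho$, and use \eqref{eq:circle} and \eqref{eq:adapted}. Denoting the mean over the circle $|\zeta|=\rho$ by square brackets, we find
\begin{align*}
[g_{2\bar2}(u)]&=g_{2\bar2}(o_\rho)+A\rho^2+O\big(|a|\rho^2+|t|+\rho^3\big),\\
[\,|b|^2_u\,]&=|b|_p^2+O\big(|a|^2(|a|+\rho)\big),\\
[\zeta^{-1}\langle b,\partial_2\rangle_u]&=B_1a_1+O\big(|a|(|a|+|t|\rho^{-2}+\rho)\big).
\end{align*}
Also $|o_\rho-o|=|a|T^{-1}\log(\rho|t|^{-1/2})$. We integrate against $4\pi\rho\,d\rho$, noting that $\int d\rho/\rho=T/2$, and obtain
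\begin{equation}\label{eq:half}
2\int_{S_1}|\partial_{\bar\zeta}u|^2\,dA\approx2\pi|t|\,g_{2\bar2}(o)+2\pi A|t|^2T+\frac{\pi|b|_p^2}{2T}-2\pi\re(tB_1a_1).
\end{equation}
The construction is symmetric under exchanging the indices $1,2$ and replacing $(\zeta,t)$ by $(\bar\xi,\bar t)$. This gives the corresponding formula for $S_2$. When these two formulas and \eqref{eq:disc} are inserted in \eqref{eq:split}, the terms containing $g_{1\bar1}(o)$ and $g_{2\bar2}(o)$ cancel, and the expansion follows.

\emph{Positivity.} Put $x=|t|T^{1/2}$ and $y_j=|a_j|T^{-1/2}$, so that $\sz=x^2+y_1^2+y_2^2$. Then
\[
\pi^{-1}\mathfrak q\geq4Ax^2-4|B_1|xy_1-4|B_2|xy_2+g_{1\bar1}(p)y_1^2+g_{2\bar2}(p)y_2^2-2|\delta|y_1y_2 .
\]
By \eqref{eq:kappa:chart} and \eqref{eq:H} this quadratic form is positive definite for $s=s_*$, hence also for nearby $s$. The upper bound on $\mathfrak q$ is clear.
\end{proof}

The error in the harmonic map equation will be measured with the weights
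\[
w_0=\varrho^{1/2}+T^{-2},\qquad w_1=\varrho^{1/2}+T^{-1}.
\]
Note that $w_1^2\leq2w_0$, $\int w_0\leq C$ and $|du|\leq Cw_1$.

\begin{lemma}\label{lem:tension}
The tension field $\tau$ of $u_{t,a}$ satisfies
\[
|\tau|+|\nabla\tau|\leq C\Big(|t|+\frac{|a|}T\Big)w_0+C\frac{|a|^2}{T^2}.
\]
\end{lemma}

\begin{proof}
(Anti)holomorphic maps to a K\"ahler manifold are harmonic, so on the caps $\tau=O(|t|+|a|/T)$. On $\cA$ the coordinates of $u$ are harmonic functions, so
\[
\tau^k=4\,\Gamma^k_{ij}(u)\Big(\zeta\partial_1+\frac b{2T}\Big)^i\Big(-\bar\xi\partial_2+\frac b{2T}\Big)^j .
\]
By \eqref{eq:adapted} we have $\Gamma^k_{12}(u)=O(\varrho+|a|)$. Since $|\zeta\xi|=|t|$, this gives
\[
|\tau|\leq C\big(\varrho|t|+|a||t|+\varrho|a|T^{-1}+|a|^2T^{-2}\big).
\]
Finally $|a||t|\leq C|a|T^{-3}$. The derivative is estimated in the same way.
\end{proof}

\section{Perturbation to minimal spheres}\label{sec:perturb}

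We look for a harmonic map of the form $\exp_uv$, where $u=u_{t,a}$ and $v$ is a section of $u^*TX$. The functional $\cE(v)=E(\exp_uv)$ has Hessian at $v=0$ equal to
\[
I(v)=-\int g(\cL v,v),\qquad \cL v=\Delta v+\tr R(v,du)du .
\]
This form is nearly degenerate along the reparametrisations of $\Sigma_1$ and $\Sigma_2$, a space of real dimension $12$. We first minimise $\cE$ transversally to this space, and then minimise over the six real parameters $(t,a)$. The other six directions are accounted for by the M\"obius invariance of the energy. Throughout this section $|s-s_*|$, $|t|$ and $|a|$ are sufficiently small.

\subsection{The linear problem on the building blocks}
We treat the two curves and the cylinder separately.

\begin{lemma}\label{lem:curves}
Let $f\colon\PP^1\to X$ parametrise a smooth rigid rational curve. The Hessian of the energy at $f$ is non-negative on $H^1(f^*TX)$, and it vanishes only on the sections $df(Z)$, with $Z$ a conformal vector field.
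\end{lemma}

\begin{proof}
Within a homotopy class, $E$ differs from $2\int|\partial_{\bar\zeta}f|^2dA$ by a constant. So the Hessian is $4\int|\nabla_{\bar\zeta}v|^2dA$, which vanishes only on holomorphic sections of $f^*TX$. By rigidity these are tangent to the curve.
\end{proof}

Fix $\alpha\in(0,1)$. For a weight $w$ let $|h|_w=\sup_xw(x)^{-1}\|h\|_{C^{0,\alpha}(B_1(x))}$. We use the three norms
\[
\|v\|^2=\int\big(|\nabla v|^2+w_0|v|^2\big),\qquad
\|v\|_\cX=\sup|v|+|\nabla v|_{w_1}+|\Delta v|_{w_0},\qquad
\|h\|_\cY=|h|_{w_0}.
\]
For fixed $t$ they are equivalent to the $H^1$, $C^{2,\alpha}$ and $C^{0,\alpha}$ norms.

\begin{lemma}\label{lem:cylinder}
\leavevmode
\begin{enumerate}
\item Every section $v$ of $u^*TX$ satisfies $\|v\|^2\leq C\int|\nabla v|^2+C\int_{\mathrm{caps}}|v|^2$.
\item Every function $v$ on $\cA$ satisfies $\|v\|_\cX\leq C\|\Delta v\|_\cY+C\|v\|_{C^{2,\alpha}(\partial\cA)}$, with norms taken over $\cA$.
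\end{enumerate}
\end{lemma}

\begin{proof}
Write $\cA=[0,T]\times S^1$, with coordinate $y$ on the first factor. Let $d(y)=\min\{y,T-y\}$, so that $\varrho=e^{-d}$. We have
\begin{equation}\label{eq:moment}
\int_0^T(1+d)\,w_0\,dy\leq C .
\end{equation}
By the trace theorem on the caps and the Cauchy--Schwarz inequality along the neck, $\int_{\{y\}\times S^1}|v|^2$ is at most $1+d(y)$ times the right-hand side of (1). So (1) follows from \eqref{eq:moment}.

For (2), assume that the two norms on the right are at most $1$. Let $v_0(y)$ be the mean of $v$ over $\{y\}\times S^1$, so that $|v_0''|\leq w_0$. The Green function of the interval and \eqref{eq:moment} give $|v_0|\leq C$ and $|v_0'(T/2)|\leq C/T$. Integrating from $T/2$ we get $|v_0'|\leq Cw_1$. On functions of mean zero on each circle, the Green and Poisson kernels of the cylinder decay like $e^{-|y-y'|}$. Since $w_0(y')\leq e^{|y-y'|/2}w_0(y)$, it follows that $|v-v_0|\leq Cw_0$. Local Schauder estimates for $v-v_0$ complete the proof.
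\end{proof}

\subsection{The linear problem}
Fix a real basis $Z_1,\dots,Z_6$ of the conformal vector fields on $\PP^1$, and a non-zero smooth function $\chi\geq0$ supported in $\{|\zeta|\geq3\}$. Let $\psi_1,\dots,\psi_6$ be the sections $\chi\,du(Z_i)$. Define $\psi_7,\dots,\psi_{12}$ in the same way using the coordinate $\xi$. The \emph{slice} $\cS=\cS_{t,a}$ is the space of sections of $u^*TX$ that are $L^2$-orthogonal to all the $\psi_i$.

\begin{proposition}[Uniform coercivity]\label{prop:coercive}
We have $I(v)\geq c\|v\|^2$ for all $v\in\cS$.
\end{proposition}

\begin{proof}
Otherwise there are $(s_k,t_k,a_k)\to(s_*,0,0)$ and $v_k\in\cS$ with $\|v_k\|=1$ and $\limsup I(v_k)\leq0$. On compact subsets of $\{\zeta\neq0\}$ the maps $u_k$ converge smoothly to $f_1(\zeta)$. In the coordinate $\xi$, on compact subsets of $\{\xi\neq0\}$, they converge to $f_2(\bar\xi)$. Along a subsequence, $v_k$ converges on these two punctured spheres to sections $v^{(1)}$ and $v^{(2)}$, weakly in $H^1_{\mathrm{loc}}$ and strongly in $L^2_{\mathrm{loc}}$. The limits have finite Dirichlet integral and are square integrable for the round metric. As a point has zero capacity, they belong to $H^1(\PP^1)$.

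By \eqref{eq:du} we have $|du|^2\leq C(\varrho+|a|^2)w_0$. So the region $\{\varrho<\varrho_0\}$ contributes at most $C(\varrho_0+|a_k|^2)$ to the curvature term of $I(v_k)$. This term therefore converges to the sum of the curvature terms of $v^{(1)}$ and $v^{(2)}$. By lower semicontinuity, the sum of the Hessians of the energy at $v^{(1)}$ and $v^{(2)}$ is non-positive. Lemma \ref{lem:curves} shows that both limits come from conformal vector fields, and the conditions defining $\cS$ force them to vanish.

Hence the curvature term of $I(v_k)$ tends to zero, and so do $\int|\nabla v_k|^2$ and $\int_{\mathrm{caps}}|v_k|^2$. This contradicts Lemma \ref{lem:cylinder}(1).
\end{proof}

\begin{proposition}[Uniform inverse]\label{prop:inverse}
For every $h\in C^{0,\alpha}(u^*TX)$ there are unique $v\in\cS\cap C^{2,\alpha}$ and $\mu\in\R^{12}$ with $\cL v=h+\sum\mu_i\psi_i$. They satisfy $\|v\|_\cX+|\mu|\leq C\|h\|_\cY$.
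\end{proposition}

\begin{proof}
Since $\int w_0\leq C$, we have $|\int g(h,v')|\leq C\|h\|_\cY\|v'\|$ for all $v'$. Proposition \ref{prop:coercive} and the Lax--Milgram theorem give a unique weak solution, with $\|v\|\leq C\|h\|_\cY$. Testing the equation against the $\psi_i$ bounds $\mu$. By interior estimates $v\in C^{2,\alpha}$, and for each fixed $\varrho_0>0$
\begin{equation}\label{eq:interior}
\|v\|_{C^{2,\alpha}(\{\varrho\geq\varrho_0\})}\leq C(\varrho_0)\|h\|_\cY .
\end{equation}
On $\cA$ we trivialise $u^*TX$ by the chart. By \eqref{eq:du}, and since the coordinates of $u$ are harmonic, $\cL v$ differs from the componentwise Laplacian of $v$ by terms of the form
\[
O\big(\varrho+|a|/T\big)\,dv+O\big((\varrho+|a|/T)^2\big)\,v ,
\]
with the same bounds on the derivatives of the coefficients. The same holds for $\Delta v$, so the norm $\|v\|_\cX$ on $\cA$ may be computed componentwise. On $\{\varrho\leq\varrho_0\}$ the displayed terms have $\cY$-norm at most $C(\varrho_0^{1/2}+|a|)\|v\|_\cX$. Lemma \ref{lem:cylinder}(2) and \eqref{eq:interior} now give
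\[
\|v\|_\cX\leq C(\varrho_0)\|h\|_\cY+C(\varrho_0^{1/2}+|a|)\|v\|_\cX .
\]
For small $\varrho_0$ and $|a|$ the last term is absorbed by the left-hand side.
\end{proof}

\subsection{The non-linear problem}
We first solve the problem on the slice.

\begin{proposition}[Reduction]\label{prop:reduction}
There are $r,r_0>0$ such that the following holds for $s$ near $s_*$, $0<|t|<r$ and $|a|<r$. The functional $\cE$ is strictly convex on the ball $\{v\in\cS:\|v\|_\cX\leq r_0\}$. It attains its minimum there at a smooth interior point $v_{t,a}$, with
\begin{equation}\label{eq:v}
\|v_{t,a}\|_\cX\leq C\Big(|t|+\frac{|a|}T+|a|^2\Big).
\end{equation}
The minimum value $V(t,a)$ is continuous in $(t,a)$ and satisfies
\begin{equation}\label{eq:V}
c\,\sz\leq V(t,a)-E_0+4\pi\re(\delta t)\leq C\,\sz .
\end{equation}
\end{proposition}

\begin{proof}
Write the $L^2$-gradient of $\cE$ as $-(\tau+\cL v+\cN(v))$. By the composition formula for the tension field, the gradient is a sum of terms that are either linear in $(\tau,\Delta v)$ or quadratic in $(du,\nabla v)$. Their coefficients are smooth functions of the point $(u,v)\in TX$. Using \eqref{eq:du}, Lemma \ref{lem:tension} and $w_1^2\leq2w_0$, we obtain
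\[
\|\cN(v)-\cN(v')\|_\cY\leq C\big(\|v\|_\cX+\|v'\|_\cX\big)\|v-v'\|_\cX
\]
on the unit ball of $\cX$. Lemma \ref{lem:tension} also gives $\|\tau\|_\cY\leq C(|t|+|a|/T+|a|^2)$. By Proposition \ref{prop:inverse} and the contraction principle, there is $v_{t,a}\in\cS$ satisfying \eqref{eq:v} at which the gradient is a linear combination of the $\psi_i$. Thus $v_{t,a}$ is a critical point of $\cE|_\cS$. It is smooth by elliptic regularity, and it depends continuously on $(t,a)$.

The energy density of $\exp_uv$ is a quadratic form in $(du,\nabla v)$, with coefficients smooth in $(u,v)$. Hence for $\|v\|_\cX\leq1$
\[
\big|d^2\cE_v(v',v')-I(v')\big|\leq C\|v\|_\cX\int\big(|\nabla v'|^2+w_1^2|v'|^2\big)\leq C\|v\|_\cX\|v'\|^2 .
\]
By Proposition \ref{prop:coercive} we can choose $r_0$ so that $d^2\cE_v(v',v')\geq c\|v'\|^2$ whenever $\|v\|_\cX\leq r_0$ and $v'\in\cS$. For small $r$ the critical point $v_{t,a}$ lies inside this ball, and is therefore the minimiser.

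Since $\int T^{-2}\leq CT^{-1}$, Lemma \ref{lem:tension} and the Cauchy--Schwarz inequality give
\[
|d\cE_0(v)|\leq C\Big(|t|+\frac{|a|}T+\frac{|a|^2}{T^{1/2}}\Big)\|v\|\leq C(\eta\,\sz)^{1/2}\|v\| .
\]
By convexity it follows that
\[
\cE(0)\geq V(t,a)\geq\cE(0)-C(\eta\,\sz)^{1/2}\|v_{t,a}\|+\tfrac c2\|v_{t,a}\|^2\geq\cE(0)-C\eta\,\sz .
\]
After decreasing $r$, the bounds \eqref{eq:V} follow from Proposition \ref{prop:energy}.
\end{proof}

We can now prove the gluing theorem.

\begin{theorem}\label{thm:gluing}
Consider a continuous family of configurations satisfying \eqref{eq:H}. Let $s$ be sufficiently close to $s_*$, and suppose that the two curves are not orthogonal for $g_s$. Then $(X,g_s)$ contains an embedded minimal $2$-sphere $\Sigma$ with the following properties:
\begin{enumerate}
\item $[\Sigma]=[\Sigma_1]-[\Sigma_2]$;
\item for every smooth variation $\Sigma^\epsilon$ of $\Sigma$ we have $\Area(\Sigma^\epsilon)\geq\Area(\Sigma)$ for small $\epsilon$, so that $\Sigma$ is stable;
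\item $\Area(\Sigma)<E_0$, and $E_0-\Area(\Sigma)\to0$ as $s\to s_*$.
\end{enumerate}
Moreover, every Riemannian metric sufficiently close to $g_s$ in $C^\infty$ has an embedded minimal sphere satisfying \textup{(1)} and \textup{(2)}.
\end{theorem}

\begin{proof}
We keep $r$ and $r_0$ fixed, and let $o(1)$ refer to the limit $s\to s_*$, in which $\delta\to0$.

\emph{Step 1: $V$ has a minimum.} Since $\delta\neq0$, the upper bound in \eqref{eq:V} gives $V(t,0)<E_0$ when $t$ is a small positive multiple of $\bar\delta$. Conversely, if $V(t,a)<E_0$, the lower bound gives $c\,\sz<4\pi|\delta||t|$. Hence
\begin{equation}\label{eq:location}
|t|T\leq C|\delta|,\qquad |a|^2\leq C|\delta||t|T\leq C|\delta|^2,\qquad E_0-V(t,a)\leq4\pi|\delta||t| .
\end{equation}
For small $\delta$, each set $\{V\leq E'\}$ with $E'<E_0$ is therefore a compact subset of $\{0<|t|<r,\ |a|<r\}$. So $V$ attains its minimum. Let $(t,a)$ be any minimum point, and put $u=u_{t,a}$, $v=v_{t,a}$ and $U=\exp_uv$. By \eqref{eq:location} and \eqref{eq:v},
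\begin{equation}\label{eq:small}
|t|+|a|=o(1),\qquad \frac{|a|}T+\|v\|_\cX=o(|t|^{1/2}).
\end{equation}

\emph{Step 2: no small variation of $U$ has less energy.} Let $U^\epsilon$ be a smooth variation of $U$. For $(t',a')$ near $(t,a)$ and a M\"obius transformation $\gamma$ near the identity, write $U^\epsilon\circ\gamma=\exp_{u_{t',a'}}v'$. Let $\Psi(\epsilon;t',a',\gamma)\in\R^{12}$ be the vector of $L^2$-products of $v'$ with the sections $\psi_i$ that define $\cS_{t',a'}$. It vanishes at $(0;t,a,\mathrm{id})$. We claim that its derivative in $(t',a',\gamma)$ at this point is invertible.

The first six components of $\Psi$ are integrals over $\{|\zeta|\geq3\}$, where $u_{t',a'}=f_1(\zeta+a_1')$. In the variable $\xi'=t'/\zeta$, the last six are integrals over $\{|\xi'|\geq3\}$, where $u_{t',a'}=f_2(\bar\xi'+a_2')$. We differentiate along the complex directions $t\partial_{t'}$, $\partial_{a_1'}$, $\partial_{a_2'}$ and along the M\"obius fields $\zeta\partial_\zeta$, $\zeta^2\partial_\zeta$, $\xi^2\partial_\xi$. Up to sign and up to $O(\|v\|_\cX)$, the resulting variations of $v'$ on the two discs are the images under $du$ of
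\[
(0,\xi\partial_\xi),\quad(\partial_\zeta,0),\quad(0,\partial_\xi),\quad(\zeta\partial_\zeta,-\xi\partial_\xi),\quad(\zeta^2\partial_\zeta,-t\partial_\xi),\quad(-t\partial_\zeta,\xi^2\partial_\xi).
\]
As $t\to0$ these converge to a complex basis of the space of pairs of conformal vector fields. That space pairs non-degenerately with the $\psi_i$, which proves the claim.

By the implicit function theorem there are $t^\epsilon,a^\epsilon,\gamma^\epsilon$, depending continuously on $\epsilon$, for which $v'\in\cS_{t^\epsilon,a^\epsilon}$. For small $\epsilon$ we also have $\|v'\|_\cX<r_0$. Hence
\begin{equation}\label{eq:locmin}
E(U^\epsilon)=E(U^\epsilon\circ\gamma^\epsilon)\geq V(t^\epsilon,a^\epsilon)\geq V(t,a)=E(U).
\end{equation}
In particular $U$ is harmonic. Its domain is a sphere, so $U$ is also weakly conformal.

\emph{Step 3: $U$ is an embedding.} On $\cA$, the map $u_{t,0}$ is a conformal embedding onto the surface
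\[
N_t=\{z_1\bar z_2=t,\ |z_1|\leq1,\ |z_2|\leq1\}\subset\C^2
\]
with its Euclidean metric, and it stretches lengths by a factor at least $\varrho\geq|t|^{1/2}$. By \eqref{eq:small} we have $|d(U-u_{t,0})|=o(|t|^{1/2})$ in the chart. So $U|_\cA$ differs from the inclusion of $N_t$ by a map whose Lipschitz constant for the intrinsic distance is $o(1)$.

The intrinsic and Euclidean distances on $N_t$ are comparable, uniformly in $t$. Indeed, each of the halves $\{|z_1|\geq|z_2|\}$ and $\{|z_2|\geq|z_1|\}$ is a $1$-Lipschitz graph over a round annulus. If two points in different halves are at Euclidean distance $d$, then each is within intrinsic distance $\sqrt2\,d$ of the common circle. It follows that $U|_\cA$ is an embedding.

On compact subsets of $\{\zeta\neq0\}$ and of $\{\xi\neq0\}$, the map $U$ converges in $C^1$ to the embeddings $f_1(\zeta)$ and $f_2(\bar\xi)$ as $s\to s_*$. So $U$ is an immersion. Since $\Sigma_1\cap\Sigma_2=\{p\}$, the images of any double points of $U$ would have to converge to $p$. Both preimages would then lie in $\cA$, which we have excluded.

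\emph{Step 4: conclusion.} The image $\Sigma$ of $U$ is an embedded minimal sphere of area $V(t,a)$. Property (1) holds because $U$ is homotopic to $u$, and (3) follows from \eqref{eq:location}. By uniformisation with smooth dependence on the metric, any smooth variation $\Sigma^\epsilon$ has conformal parametrisations $U^\epsilon$ that form a smooth variation of $U$. Then $\Area(\Sigma^\epsilon)=E(U^\epsilon)$, and (2) follows from \eqref{eq:locmin}.

Finally, fix $s$ and let $K$ be a compact neighbourhood of the set of minimum points of $V$. Given a Riemannian metric $g'$, keep the maps $\exp_uv$ and the slices defined by $g_s$, but compute the energy with $g'$. Suppose that $g'$ is close to $g_s$ and $(t,a)\in K$. The new functional is still strictly convex on the ball of Proposition \ref{prop:reduction}. By the implicit function theorem it has a minimiser there which is $C^{2,\alpha}$-close to $v_{t,a}$. The new reduced energy is uniformly close to $V$ on $K$. It therefore attains its minimum over $K$ at an interior point close to a minimum point of $V$. Embeddedness and the invertibility in Step 2 are open conditions, so the arguments above apply to the resulting map.
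\end{proof}

\begin{theorem}\label{thm:main}
There is a non-empty open set $\mathcal U$ of quintic polynomials in five variables such that, for every $G\in\mathcal U$, the threefold $X=\{G=0\}$ is smooth and its Ricci-flat K\"ahler metric has an embedded minimal $2$-sphere $\Sigma$ with the following properties:
\begin{enumerate}
\item no small variation of $\Sigma$ decreases its area, so that $\Sigma$ is stable;
\item $\Sigma$ is null-homotopic;
\item $\Sigma$ is neither holomorphic nor antiholomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the family $(X_s,L_1,L_2)$ of Proposition \ref{prop:family} and trivialise it smoothly near $s_*$. The Ricci-flat metrics depend continuously on $s$ by Proposition \ref{prop:conv}, and so do the adapted charts constructed in Section \ref{sec:charts}. Condition \eqref{eq:H} holds, and there are values of $s$ arbitrarily close to $s_*$ for which the lines are not orthogonal. Fix one of them to which Theorem \ref{thm:gluing} applies.

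By Proposition \ref{prop:conv} again, the last assertion of Theorem \ref{thm:gluing} applies to the Ricci-flat metric of every quintic $X$ close to $X_s$. This gives an embedded minimal sphere $\Sigma\subset X$ that satisfies (1) and represents $[L_1]-[L_2]$. By the Lefschetz hyperplane theorem $X$ is simply connected and $H_2(X;\Z)\to H_2(\PP^4;\Z)$ is an isomorphism. So $[\Sigma]=0$, and (2) follows from the Hurewicz theorem. Finally $\int_\Sigma\omega=0$, whereas an (anti)holomorphic curve has $|\int_\Sigma\omega|=\Area(\Sigma)$.
\end{proof}

\section{Other K\"ahler manifolds}\label{sec:other}

Apart from rigidity, condition \eqref{eq:H} only involves the metric near one point. If the metric is not required to be Ricci-flat, it can always be arranged.

\begin{corollary}
Let $X$ be a compact K\"ahler manifold containing two rigid smooth rational curves $\Sigma_1,\Sigma_2$ that meet at exactly one point, with distinct tangent lines. Then every K\"ahler class contains a K\"ahler metric for which $[\Sigma_1]-[\Sigma_2]$ is represented by an embedded stable minimal sphere that is neither holomorphic nor antiholomorphic.
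\end{corollary}

\begin{proof}
Choose coordinates in which the curves are the first two axes. Let $\varphi$ be a local potential of a metric in the given class, and let $\chi$ be a cut-off function equal to $1$ on a ball about the origin. For small $\epsilon>0$ the function $\varphi+\epsilon\chi\log|z|^2$ is strictly plurisubharmonic away from the origin. On the ball, replace it by its regularised maximum with $|z|^2+|z_1z_2|^2-C$, where $C$ is so large that nothing changes near the boundary. We obtain a smooth K\"ahler metric in the same class, with potential $|z|^2+|z_1z_2|^2$ near the origin. For this metric the curves are orthogonal and $\kappa=-1$.

Adding $s\chi\re(z_1\bar z_2)$ to the potential gives a family that satisfies \eqref{eq:H} with $s_*=0$, and in which the curves are not orthogonal for $s\neq0$. Let $\Sigma$ be the sphere provided by Theorem \ref{thm:gluing} for small $s\neq0$. Its area is close to $\Area(\Sigma_1)+\Area(\Sigma_2)$, so it exceeds $|\int_\Sigma\omega|=|\Area(\Sigma_1)-\Area(\Sigma_2)|$. Hence $\Sigma$ is not (anti)holomorphic.
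\end{proof}

\end{document}
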